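\documentclass{amsart}

\usepackage{amssymb}
\usepackage[all]{xy}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\F{{\mathbb F}}
\def\Gm{{\mathbb G}_m}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\E{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\M{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\O{{\mathcal O}}
\def\Y{{\mathcal Y}}
\def\G{\Gamma}
\def\Ghat{\widehat{\G}}
\def\Pihat{\widehat{\Pi}}
\def\Mbar{\overline{\M}}
\def\Kbar{{\overline{K}}}
\def\Fbar{{\overline{F}}}
\def\Dtilde{\widetilde{D}}
\def\SL{{\mathrm{SL}}}
\def\GL{{\mathrm{GL}}}
\def\Sp{{\mathrm{Sp}}}
\def\tame{{\mathrm{t}}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Gal{\operatorname{Gal}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
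\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Good Reduction of Coverings of Moduli Spaces of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A finite quotient of the mapping class group defines a covering of the moduli
stack $\M_{g,n}$. It also defines a Belyi map for each pair of curves that
fill a four-holed sphere and meet twice. We prove that, when $g\neq 1$, the
covering has good reduction at a prime $p$ if and only if these Belyi maps do.
No assumption is made on the quotient or on $p$.

This gives a presentation of the tame fundamental group of $\M_{g,n}$ in
characteristic $p$ in terms of that of $\P^1-\{0,1,\infty\}$, and so extends
Grothendieck's two-level principle to positive characteristic. It also extends
the unramifiedness theorem for relative pro-$\ell$ completions of mapping class
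groups to general profinite quotients. The main tool is a Lefschetz theorem:
good reduction of a covering can be tested on a divisor whose normal bundle has
positive degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime number, $k$ an algebraic closure of $\F_p$, and $W$ the ring
of Witt vectors of $k$. Let $\Kbar$ be an algebraic closure of $W[1/p]$, and
choose an isomorphism $\Kbar\cong\C$. Suppose that $U$ is a scheme or stack over
$W$. A finite \'etale covering of $U_\Kbar$ has {\em good reduction} if it is
the base change of a finite \'etale covering of $U_R$, where $R$ is the ring of
integers of a finite extension of $W[1/p]$.

The case that concerns us is the moduli stack $\M_{g,n}$ of smooth $n$-pointed
curves of genus $g$, where $2g-2+n>0$. The fundamental group of its geometric
generic fiber is the profinite completion $\Ghat_{g,n}$ of the mapping class
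group. Specialization to the tame fundamental group of the special fiber gives
an exact sequence
$$
1\to J_{g,n}\to \Ghat_{g,n}\to \pi_1^\tame(\M_{g,n/k})\to 1,
$$
and a covering has good reduction exactly when $J_{g,n}$ acts trivially on its
fiber. The problem is to find $J_{g,n}$.

Two general sources of coverings with good reduction are known. One is the
Teichm\"uller level structures of order prime to $p$ of Deligne and Mumford
\cite{DM}; see also \cite{ACV}. The other is Grothendieck's theorem \cite{SGA1}
on Galois coverings of degree prime to $p$. Hain and Matsumoto
\cite[Thm.~3]{HM}, following Mochizuki and Tamagawa, combined the two to prove
that the relative pro-$\ell$ completion $\G_{g,n}^{(\ell)}$ is unramified at
every $p\neq\ell$. Watanabe \cite{watanabe} used this comparison to study
rational points of universal curves in characteristic $p$. Neither source says
anything about a general finite quotient of $\G_{g,n}$ whose order is divisible
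by $p$. When $g\ge 3$, it is not even known whether every finite quotient comes
from a level structure.

Our answer is expressed in terms of the smallest moduli space
$\M_{0,4}=\P^1-\{0,1,\infty\}$. Its fundamental group $\Pi$ is freely generated
by the standard loops $x$ and $y$ about $0$ and $1$. Set
$J_0=J_{0,4}\subset\Pihat$. Let $S$ be an oriented surface of genus $g$ with $n$
punctures, and denote the Dehn twist about a simple closed curve $c$ by
$t_c$.\footnote{Twists are normalized to be the classes of positively oriented
loops about the boundary divisors of $\Mbar_{g,n}$.} A {\em lantern pair} is a
pair $(a,b)$ of simple closed curves in $S$ with geometric intersection number
$2$ and algebraic intersection number $0$. Such a pair fills a four-holed
sphere. It defines a homomorphism
$$
\phi_{a,b}:\Pihat\to\Ghat_{g,n},\qquad x\mapsto t_a,\quad y\mapsto t_b.
$$
If $\rho:\Ghat_{g,n}\to G$ is a finite quotient, then $\rho\circ\phi_{a,b}$
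defines a covering of $\P^1-\{0,1,\infty\}$, which we call the {\em Belyi map}
of $(\rho,a,b)$. Each $\rho$ has only finitely many Belyi maps up to
isomorphism.

\begin{bigtheorem}
\label{thm:main}
Suppose that $g\neq 1$. The covering of $\M_{g,n}$ defined by a finite quotient
$\rho$ of $\G_{g,n}$ has good reduction at $p$ if and only if the Belyi map of
$(\rho,a,b)$ has good reduction at $p$ for every lantern pair $(a,b)$.
Equivalently, $J_{g,n}$ is the closed normal subgroup of $\Ghat_{g,n}$ generated
by the subgroups $\phi_{a,b}(J_0)$.
\end{bigtheorem}

In genus $1$ the statement fails for every $n$ (Remark~\ref{rem:genus1}). There
one has to test the covering on one-holed tori as well, and
Theorem~\ref{thm:dim1} shows that this is enough. The group $J_0$ itself has no
known explicit description; see \cite{raynaud,wewers} for results on the
reduction of Belyi maps. By Theorem~\ref{thm:main}, every criterion for the good
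reduction of Belyi maps yields one for coverings of $\M_{g,n}$.

Grothendieck \cite{esquisse} proposed that the fundamental groups of all the
$\M_{g,n}$ are governed by the moduli spaces of dimension at most $2$. Over $\C$
this {\em two-level principle} is a theorem of surface topology (cf.\
\cite{GL}). One form of it is the presentation of $\G_{g,n}$ due to Gervais
\cite{gervais} and Luo \cite{luo}. The generators are all Dehn twists, and each
relation is attached to two curves that are disjoint, meet once, or form a
lantern pair. Theorem~\ref{thm:main} says that the principle holds in
characteristic $p$, and that the new relations all come from $\M_{0,4}$.

\begin{bigcorollary}
\label{cor:presentation}
If $g\neq 1$, then $\pi_1^\tame(\M_{g,n/k})$ is the profinite group generated by
the Dehn twists, subject to the relations of Gervais and Luo and to the
relations $w(t_a,t_b)=1$, where $(a,b)$ is a lantern pair and $w(x,y)=1$ is a
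relation in $\pi_1^\tame(\P^1_k-\{0,1,\infty\})$. \qed
\end{bigcorollary}

This may be compared with Oda's prediction, established in
\cite{IN,matsumoto,takao}, that the constant field of the pro-$\ell$ universal
monodromy is the same in every genus as it is for $\P^1-\{0,1,\infty\}$.

The next consequence is a purely group theoretic criterion. As in
\cite[\S7]{HM}, let $G_\Q$ act on $\Ghat_{g,n}$ via the tangential base point
given by the universal deformation over $\Z[[q_1,\dots,q_{3g-3+n}]]$ of a
maximally degenerate curve \cite{IN}.

\begin{bigcorollary}
\label{cor:galois}
Suppose that $g\neq1$ and that $G$ is a profinite quotient of $\Ghat_{g,n}$.
Suppose that, for each lantern pair $(a,b)$, the closed subgroup of $G$
generated by $t_a$ and $t_b$ has order prime to $p$. Then $G$ is a quotient of
$\pi_1^\tame(\M_{g,n/k})$. Every inertia subgroup of $G_\Q$ at $p$ preserves the
kernel of $\Ghat_{g,n}\to G$ and acts trivially on $G$.
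\end{bigcorollary}

So in the theorems of Grothendieck and Beckmann \cite{beckmann}, applied to
$\M_{g,n}$, the order of the whole group can be replaced by the orders of
certain subgroups with two generators. The images of $t_a$ and $t_b$ in
$\Sp_g(\F_\ell)$ commute and have order dividing $\ell$, so $t_a$ and $t_b$
generate a pro-$\ell$ subgroup of $\G_{g,n}^{(\ell)}$. The theorem of Hain and
Matsumoto for $\G_{g,n}$, $g\neq1$, is therefore a special case.
Example~\ref{ex:quantum} treats the quotients that come from quantum
representations. We do not settle the question, raised in \cite{HM}, of whether
$\G_{g,n}^{(\ell)}$ acts faithfully on the pro-$\ell$ surface group when
$g\ge3$.

The topological proofs of the two-level principle are not available in
characteristic $p$. We replace them by the following result. The term ``positive
degree'' is defined in Section~\ref{sec:lefschetz}. Ample line bundles on
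varieties of positive dimension have positive degree, but the condition is much
weaker than ampleness.

\begin{bigtheorem}
\label{thm:lefschetz}
Let $X$ be a smooth proper Deligne--Mumford stack over $W$ with connected
geometric fibers. Let $A$ be a non-zero effective divisor on $X$ whose support
$D$ is a relative normal crossing divisor. Suppose that $\O_X(A)$ has positive
degree on every irreducible component of $D_k$. Then a finite \'etale covering
of $X_\Kbar$ has good reduction if and only if its pullback to the normalization
of $D$ has good reduction.
\end{bigtheorem}

When $X$ is a projective scheme of relative dimension at least $3$ and $A$ is
ample, this follows from Grothendieck's Lefschetz theorem \cite{SGA2}; see
\cite{EK} for the tame version. We need relative dimension $2$, where
$\pi_1(D)\to\pi_1(X)$ is far from injective, and we need divisors that are not
ample. A different criterion for good reduction, in terms of points, is due to
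Cadoret and Tamagawa (see \cite{gatine}).

The proof of Theorem~\ref{thm:lefschetz} uses the fact that high negative powers
of the normal bundle have no sections, as do the algebraization theorems of
Hartshorne \cite{hartshorne} and Bost \cite{bost}. Here the vanishing is applied
modulo $p$, where it bounds the denominators of the covering. To apply the
theorem to $\Mbar_{g,n}$, we show that the normal bundle of the divisor of
irreducible nodal curves has positive degree when $g\ge2$. The idea of measuring
degrees against a power of a $\psi$-class is taken from Pandharipande
\cite{pandharipande}. Induction then reduces Theorem~\ref{thm:main} to the
boundary strata of dimension $1$. The strata of genus $1$ are removed at the end
by a centrality argument, in the style of those used for the congruence subgroup
problem \cite{BMS}.

\section{Good Reduction of Coverings}

\subsection{Basic properties}

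All stacks are separated Deligne--Mumford stacks. A {\em covering} is a finite
\'etale morphism. The letter $K$ denotes a finite extension of $W[1/p]$ in
$\Kbar$, which we enlarge when necessary. Its ring of integers is $R$, and
$\varpi$ is a uniformizer. We use Chow's Lemma, the finiteness of coherent
cohomology and Grothendieck's existence theorem for proper stacks
\cite{olsson}. The last of these implies that if a stack is proper over a
noetherian ring that is complete for an ideal $I$, then it has the same
coverings as its reduction modulo $I$.

By a {\em smooth model} we mean a smooth stack $U$ of finite type over $W$ for
which $U_k$ and $U_\Kbar$ are non-empty and connected. Set
$$
J(U)=\bigcap_R\ker\{\pi_1(U_\Kbar)\to\pi_1(U_R)\}.
$$
A connected covering of $U_R$ is irreducible and has an $R$-point, so its
generic fiber is geometrically connected. Thus $\pi_1(U_\Kbar)\to\pi_1(U_R)$ is
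surjective. By compactness, a covering of $U_\Kbar$ has good reduction if and
only if $J(U)$ acts trivially on its fiber. A morphism $V\to U$ of smooth models
maps $J(V)$ into $J(U)$.

\begin{lemma}
\label{lem:purity}
Let $U$ be a smooth model and $Y$ a covering of $U_K$. Suppose that $f:V\to U_R$
is a regular morphism of noetherian stacks whose image meets $U_k$. If the
covering $f^\ast Y$ of $V[1/p]$ extends to a covering of $V$, then $Y$ extends
to a covering of $U_R$. In particular, good reduction can be checked after
pullback along a smooth morphism of smooth models.
\end{lemma}

\begin{proof}
Let $\Y$ be the normalization of $U_R$ in $Y$. Since $f$ is regular, $f^\ast\Y$
is normal, and so it is the normalization of $V$ in $f^\ast Y$. By assumption
this is \'etale over $V$. As $f$ is flat, $\Y$ is \'etale over each point of the
image of $f$, and hence over the generic point of the irreducible stack $U_k$.
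The result follows from purity of the branch locus.
\end{proof}

\begin{lemma}
\label{lem:descent}
Let $D$ be a relative normal crossing divisor in a smooth $W$-stack, and let
$\Dtilde$ be its normalization. If the pullback to $\Dtilde_K$ of a covering $Y$
of $D_K$ extends to a covering of $\Dtilde_R$, then $Y$ extends to a covering of
$D_R$. If $Y$ is a torsor under a finite group, then so is the extension.
\end{lemma}

\begin{proof}
The finite surjection $\Dtilde\to D$ is a morphism of effective descent for
coverings \cite[Exp.~IX]{SGA1}. Locally, $\Dtilde\times_D\Dtilde$ and the triple
product are disjoint unions of intersections of branches of $D$, so they are
smooth over $W$. On a smooth $R$-stack, restriction of coverings to the generic
fiber is fully faithful. So the descent datum and the group action extend from
the generic fiber.
\end{proof}

\subsection{Root stacks}
\label{sec:root}

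Suppose that $X$ is a proper smooth model, that $D\subset X$ is a relative
normal crossing divisor, and that $U=X-D$. For $N$ prime to $p$, denote the
stack of $N$th roots of the branches of $D$ by $X(N)$ \cite{MO,BV}. Over an
\'etale chart $\Spec\Lambda$ on which $D$ is given by $u_1\cdots u_m=0$, it is
$$
\big[\Spec\Lambda[s_1,\dots,s_m]/(s_1^N-u_1,\dots,s_m^N-u_m)\,\big/\,\mu_N^m\big].
$$
It is a proper smooth model that contains $U$.

A covering of $U_\Kbar$ extends to $X(N)_\Kbar$ when its ramification indices
along $D$ divide $N$. By Lemma~\ref{lem:purity}, it has good reduction if and
only if this extension does. By the relative form of Abhyankar's Lemma
\cite[Exp.~XIII, \S5]{SGA1}, the ramification indices of a covering of $U_R$ are
prime to $p$, so such a covering extends to some $X(N)_R$. Consequently
\begin{equation}
\label{eq:tame}
\pi_1(U_\Kbar)/J(U)\cong\pi_1(U)\cong\varprojlim_N\pi_1(X(N)_k)
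\cong\pi_1^\tame(U_k).
\end{equation}
In particular, $J(U)$ contains the pro-$p$ part of each inertia group along $D$,
and $J(\Gm)=\Z_p$. Functoriality, applied to the projections and to sections of
them, then gives
\begin{equation}
\label{eq:product}
J(V\times\Gm^s)=J(V)\times\Z_p^s
\end{equation}
for every smooth model $V$.

\subsection{Centralizers}

The two results of this subsection are used only in Section~\ref{sec:handles}.
The first describes what good reduction on one fiber of a family implies.

\begin{proposition}
\label{prop:fiber}
Let $f:X\to B$ be a surjective morphism of proper smooth models with connected
geometric fibers, where $B$ has relative dimension $1$. Let $X_b$ be the fiber
over a point $b\in B(W)$. Let $Y$ be a torsor over $X_K$ under a finite group
$G$, and suppose that its monodromy $\rho:\pi_1(X_\Kbar)\to G$ is surjective.
Denote by $G_0$ the image in $G$ of the fundamental group of a geometric generic
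fiber of $f$. If the restriction of $Y$ to $X_{b,K}$ extends to a $G$-torsor
over $X_{b,R}$, then $\rho(J(X))$ centralizes $G_0$.
\end{proposition}

\begin{proof}
The fundamental group of the generic fiber of $f_\Kbar$ surjects onto
$\pi_1(X_\Kbar)$. So $G_0$ is normal in $G$, and so is its centralizer $C$.

Let $\Spec R[[q]]\to B_R$ be the completion of an \'etale chart along $b$. It is
a regular morphism. For an $R[[q]]$-algebra $\Lambda$, write $X_\Lambda$ for
$X\times_B\Spec\Lambda$. The given torsor over $X_{b,R}$ extends to a $G$-torsor
$Y'$ over $X_{R[[q]]}$. The pullbacks of $Y$ and $Y'$ to $X_{K[[q]]}$ agree
modulo $q$, and are therefore isomorphic.

Let $F$ be the fraction field of $R[[q]]$. The pullbacks of $Y$ and $Y'$ to
$X_F$ become isomorphic over the extension $K((q))$ of $F$, and hence over
$\Fbar$. So they are given by homomorphisms $\sigma,\sigma':\pi_1(X_F)\to G$
that agree on the normal subgroup $\pi_1(X_\Fbar)$. The image of this subgroup
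is $G_0$. For each $\gamma$, the elements $\sigma(\gamma)$ and $\sigma'(\gamma)$
thus induce the same automorphism of $G_0$. That is, $\sigma\equiv\sigma'$
modulo $C$, and $Y/C\cong Y'/C$ over $X_F$.

Now let $\Lambda$ be the localization of $R[[q]]$ at the prime $(\varpi)$, so
that $\Lambda[1/p]=F$. We have shown that the pullback of $Y/C$ to $X_F$ extends
to a covering of $X_\Lambda$. The morphism $X_\Lambda\to X_R$ is regular and its
image meets $X_k$. By Lemma~\ref{lem:purity}, $Y/C$ has good reduction.
\end{proof}

\begin{lemma}
\label{lem:central}
Let $U$ be the complement in $\P^1_W$ of finitely many disjoint sections, and
let $\rho:\pi_1(U_\Kbar)\to G$ be a finite quotient in which the loops about the
punctures have order prime to $p$. If $\rho(J(U))$ is central in $G$, then it is
trivial.
\end{lemma}

\begin{proof}
Suppose that $Z=\rho(J(U))$ is non-trivial. After dividing $G$ by a subgroup of
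$Z$, we may assume that $Z$ has prime order. By (\ref{eq:tame}), the covering
with group $G/Z$ extends to a covering $V$ of $U$. By Abhyankar's Lemma, $V$ is
the complement of disjoint sections in a smooth proper curve over $W$. If
$|Z|\neq p$, then every $Z$-torsor over $V_\Kbar$ has good reduction
\cite[Exp.~XIII, Cor.~2.9]{SGA1}. So $\rho$ kills $J(U)$, a contradiction.

Suppose that $|Z|=p$. For each $N$ prime to $p$, the group
$H^2(\pi_1(\P^1(N)_k),\Z/p)$ injects into
$$
H^2_{\text{\'et}}(\P^1(N)_k,\Z/p)=H^2_{\text{\'et}}(\P^1_k,\Z/p)=0.
$$
So $H^2(\pi_1(U),Z)=0$, and $\pi_1(U)\to G/Z$ lifts to a homomorphism
$\rho':\pi_1(U)\to G$. On $\pi_1(U_\Kbar)$ we have $\rho=\chi\rho'$, where
$\chi$ is a character with values in $Z$. The loops about the punctures have
order prime to $p$ under both $\rho$ and $\rho'$, so $\chi$ kills them. Since
they generate $\pi_1(U_\Kbar)$, we get $\rho=\rho'$. Again $\rho$ kills $J(U)$.
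\end{proof}

\section{Proof of Theorem~\ref{thm:lefschetz}}
\label{sec:lefschetz}

\subsection{Line bundles of positive degree}

Let $Z$ be an integral proper stack over $k$. A line bundle $\cN$ on $Z$ has
{\em positive degree} if there is a surjection $f:V\to Z$ from a normal
projective variety of some dimension $e\ge1$, and there are nef divisor classes
$H_1,\dots,H_{e-1}$ on $V$, such that
$$
f^\ast\cN\cdot H_1\cdots H_{e-1}>0.
$$

\begin{lemma}
\label{lem:pullback}
Suppose that $Z'\to Z$ is a surjection of integral proper stacks over $k$. A
line bundle on $Z$ has positive degree if and only if its pullback to $Z'$ does.
\end{lemma}

\begin{proof}
The ``if'' part is immediate. For the converse, take $V$ and the $H_i$ as above.
Choose a component of $V\times_ZZ'$ that dominates both factors, and a normal
projective variety $V'$ that surjects onto it. If $H$ is ample on $V'$ and
$r=\dim V'-\dim V$, then the product of $H^r$ with the pullback of
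$f^\ast\cN\cdot H_1\cdots H_{e-1}$ is positive by the projection formula.
\end{proof}

\begin{lemma}
\label{lem:vanishing}
Suppose that $\cN$ has positive degree on $Z$. If $\B$ is a coherent sheaf and
$\cF$ is a vector bundle on $Z$, then $\Hom(\B,\cF\otimes\cN^{-j})=0$ for all
sufficiently large $j$.
\end{lemma}

\begin{proof}
Choose an embedding of the torsion free sheaf
$\mathcal{H}om(f^\ast\B,f^\ast\cF)$ into a direct sum of copies of a line bundle
$L$ on $V$. A non-zero map $\B\to\cF\otimes\cN^{-j}$ is non-zero at the generic
point of $Z$, so its pullback to $V$ is non-zero. It therefore gives a non-zero
section of $L\otimes f^\ast\cN^{-j}$. Since the $H_i$ are nef, this forces
$(L-jf^\ast\cN)\cdot H_1\cdots H_{e-1}\ge0$, which bounds $j$.
\end{proof}

\subsection{Bounded denominators}

We now prove Theorem~\ref{thm:lefschetz}. The ``only if'' part is clear. Let $Y$
be a covering of $X_K$ of degree $r$ whose pullback to $\Dtilde_K$ extends to a
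covering of $\Dtilde_R$. By Lemma~\ref{lem:descent}, its restriction to $D_K$
extends to a covering of $D_R$. For each $j\ge1$, this extends uniquely to a
covering of the nilpotent thickening $jA_R$ of $D_R$. Let $\A_j$ be the
corresponding sheaf of algebras. It is locally free on $jA_R$, and so flat over
$R$. There are exact sequences
\begin{equation}
\label{eq:layers}
0\to\A_1(-jA)\to\A_{j+1}\to\A_j\to0,
\end{equation}
which remain exact modulo $\varpi$.

Let $\B$ be the coherent $\O_{X_R}$-algebra given by the normalization of $X_R$
in $Y$. The two coverings of $jA_K$ defined by $\B$ and by $\A_j$ are identified
over $D_K$, and the identification extends uniquely. This gives a compatible
system of algebra homomorphisms
$$
\varphi_j:\B\otimes_RK\to\A_j\otimes_RK,
$$
each of which is an isomorphism after restriction to $jA_K$. Regard $\varphi_j$
as an element of $M_j\otimes_RK$, where $M_j=\Hom(\B,\A_j)$. Since $X$ is
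proper, $M_j$ is a free $R$-module of finite rank.

\begin{lemma}
\label{lem:bounded}
There is an integer $c$ such that $\varpi^c\varphi_j\in M_j$ for all $j$.
\end{lemma}

\begin{proof}
Write $A_k=Z_1+\dots+Z_s$, where the $Z_i$ are integral and not necessarily
distinct. They are Cartier divisors, as $X_k$ is smooth. The sheaf $\A_1/\varpi$
has a filtration whose graded quotients are the vector bundles
$\cF_i=\A_1(-Z_1-\dots-Z_{i-1})|_{Z_i}$ on the $Z_i$. By
Lemma~\ref{lem:vanishing}, there is a $j_0$ such that
$\Hom(\B|_{Z_i},\cF_i(-jA))=0$ for all $i$ and all $j\ge j_0$. For such $j$,
$$
\Hom\big(\B,\A_1(-jA)/\varpi\big)=0.
$$
By (\ref{eq:layers}), the map
$\Hom(\B,\A_{j+1}/\varpi)\to\Hom(\B,\A_j/\varpi)$ is then injective. Since
$\A_j$ is flat over $R$, $M_j/\varpi$ is a subspace of $\Hom(\B,\A_j/\varpi)$.
It follows that
$$
M_{j+1}/\varpi\to M_j/\varpi
$$
is injective when $j\ge j_0$. So an element of $M_{j+1}\otimes K$ whose image
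lies in $M_j$ must lie in $M_{j+1}$. By induction on $j$, any $c$ with
$\varpi^c\varphi_{j_0}\in M_{j_0}$ has the required property.
\end{proof}

Choose a $k$-point of $D$. Let $\Lambda\cong R[[u_1,\dots,u_d]]$ be the complete
local ring of an \'etale chart of $X_R$ at this point, with coordinates chosen
so that $A$ is defined by a monomial $u$ in the $u_i$. Since $\Lambda$ is
strictly henselian, there are compatible algebra isomorphisms
$\A_j\otimes\Lambda\cong(\Lambda/u^j)^r$. Since $\Lambda$ is $u$-adically
complete, the maps $\varpi^c\varphi_j$ define a map
$\B\otimes\Lambda\to\Lambda^r$. Dividing by $\varpi^c$, we obtain
$$
\varphi:\B\otimes\Lambda[1/p]\to\Lambda[1/p]^r.
$$
This is an algebra homomorphism, because it is one modulo each $u^j$ and
$\bigcap_ju^j\Lambda[1/p]=0$. It is an isomorphism modulo $u$. So it defines a
morphism between coverings of the connected scheme $\Spec\Lambda[1/p]$ that is
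an isomorphism over a non-empty closed subscheme. Such a morphism is an
isomorphism.

Thus the pullback of $Y$ to $\Spec\Lambda[1/p]$ is trivial. The morphism
$\Spec\Lambda\to X_R$ is regular, as $R$ is excellent. Lemma~\ref{lem:purity}
now implies that $Y$ has good reduction. \qed

\begin{remark}
Some positivity is needed. Let $E$ be an elliptic curve over $W$, and take
$X=E\times\P^1$ and $A=\{0\}\times\P^1$. Multiplication by $p$ on $E$ gives a
covering with bad reduction that is trivial on $A$.
\end{remark}

\section{Boundary Strata}

\subsection{Positivity of the boundary}

Denote by $\Delta_0$ the divisor in $\Mbar_{g,n}$ of curves with a
non-separating node, and by $\delta_0$ its class.

\begin{proposition}
\label{prop:delta}
If $g\ge2$, then $\O(\Delta_0)$ has positive degree on $\Delta_{0/k}$.
\end{proposition}

\begin{proof}
The forgetful maps pull $\Delta_0$ back to $\Delta_0$. So, by
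Lemma~\ref{lem:pullback}, we may assume that $n=1$. The divisor $\Delta_0$ is
the image of the map $\xi:\Mbar_{g-1,3}\to\Mbar_{g,1}$ that identifies the
second and third marked points. One has \cite[\S3]{AC}
$$
\xi^\ast\delta_0=\delta_0-\psi_2-\psi_3+\delta',
$$
where $\delta'$ is the sum of the boundary divisors of reducible curves on which
these two points lie on different components. The class $\psi_1$ is nef in every
characteristic \cite{keel}, so it is enough to show that
$\xi^\ast\delta_0\cdot\psi_1^{3g-4}>0$.

Intersection numbers of these classes do not depend on the characteristic. Set
$c_h=1/(24^hh!)$. By the Witten--Kontsevich theorem \cite{kontsevich},
$\int_{\Mbar_{h,1}}\psi_1^{3h-2}=c_h$ for all $h\ge1$. The string and dilaton
equations give
$$
\int_{\Mbar_{g-1,3}}\psi_1^{3g-4}\psi_2
=\int_{\Mbar_{g-1,3}}\psi_1^{3g-4}\psi_3=(2g-2)\,c_{g-1}
$$
and
$$
\int_{\Mbar_{g-1,3}}\psi_1^{3g-4}\delta_0
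=\frac12\int_{\Mbar_{g-2,5}}\psi_1^{3g-4}
=\frac12\,c_{g-2}=12(g-1)\,c_{g-1}.
$$
(When $g=2$, the second formula uses $\int_{\Mbar_{0,5}}\psi_1^2=1=c_0$.) Since
$\delta'$ is effective,
$$
\xi^\ast\delta_0\cdot\psi_1^{3g-4}\ge 8(g-1)\,c_{g-1}>0. \qedhere
$$
\end{proof}

\begin{proposition}
\label{prop:positive}
Let $M$ be a product of stacks $\Mbar_{g_i,n_i}$ over $W$, of total relative
dimension at least $2$. There is a non-zero effective divisor $A$, supported on
the boundary of $M$, such that $\O(A)$ has positive degree on each irreducible
component of $A_k$.
\end{proposition}

\begin{proof}
If some $g_i\ge2$, take $A$ to be the pullback of $\Delta_0$ from that factor,
and apply Proposition~\ref{prop:delta} and Lemma~\ref{lem:pullback}.

Otherwise it is enough to show that, for $g\le1$, the boundary of each
$\Mbar_{g,n/k}$ of positive dimension supports an effective ample divisor $A_n$.
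The sum of the pullbacks of these is then ample on $M_k$. The claim is clear for
$\Mbar_{0,4}$ and $\Mbar_{1,1}$. On these two stacks each $\psi_i$ has positive
degree. Let $\pi:\Mbar_{g,n+1}\to\Mbar_{g,n}$ be the forgetful map. Since
$\psi_i-\pi^\ast\psi_i$ is a boundary divisor, induction and symmetry show that
every $\psi$-class in genus $\le 1$ is numerically equivalent to an effective
rational combination of boundary divisors. As $\psi_{n+1}$ is $\pi$-ample, we
can take $A_{n+1}$ to be a multiple of $\psi_{n+1}+m\pi^\ast A_n$ with $m$
large.
\end{proof}

\subsection{Strata of the root stack}
\label{sec:strata}

Fix $N$ prime to $p$, and let $X=\Mbar_{g,n}(N)$ be the root stack along the
boundary. A {\em multicurve} $\nu$ is a possibly empty set of disjoint, pairwise
non-isotopic, essential and non-peripheral simple closed curves in $S$. Let
$(g_i,n_i)$ be the types of the components of $S-\nu$. There is a gluing map
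from $\Mbar_\nu=\prod_i\Mbar_{g_i,n_i}$ to $\Mbar_{g,n}$. Set
$$
X_\nu=\big(\Mbar_\nu\times_{\Mbar_{g,n}}X\big)_{\mathrm{red}}.
$$
In the local coordinates of Section~\ref{sec:root}, the gluing map is the
inclusion of $u_1=\dots=u_e=0$, where $e=|\nu|$, and $X_\nu$ is given by
$s_1=\dots=s_e=0$. This description shows the following.
\begin{enumerate}

\item The map $X_\nu\to\Mbar_\nu$ is a proper universal homeomorphism, and
$X_\nu$ is a proper smooth model. Over the interior of $\Mbar_\nu$ the map is a
$\mu_N^e$-gerbe, and so is \'etale.

\item The reduced inverse image in $X_\nu$ of the boundary of $\Mbar_\nu$ is a
relative normal crossing divisor. Each component of its normalization is the
image of an \'etale morphism from some $X_{\nu'}$, where $\nu'$ is obtained by
adding one curve to $\nu$.

\end{enumerate}

\begin{proposition}
\label{prop:skeleton}
Suppose that $3g-3+n\ge1$. A covering of $X_\Kbar$ has good reduction if and
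only if its pullback to each $X_\nu$ of relative dimension $1$ has good
reduction.
\end{proposition}

\begin{proof}
Assume the condition in relative dimension $1$. We show by induction on the
dimension that the pullback to every $X_\nu$ of relative dimension $\ge2$ has
good reduction. Let $A$ be the pullback to $X_\nu$ of the divisor on $\Mbar_\nu$
given by Proposition~\ref{prop:positive}, and let $D$ be its support. By
Lemma~\ref{lem:pullback}, $\O(A)$ has positive degree on each component of
$D_k$. By (2), the inductive hypothesis and Lemma~\ref{lem:purity}, the covering
has good reduction on $\Dtilde$. So it has good reduction on $X_\nu$ by
Theorem~\ref{thm:lefschetz}. Now take $\nu=\emptyset$. The converse is clear.
\end{proof}

To interpret this topologically, denote by $\M_{h,\vec m}$ the moduli stack of
smooth curves of genus $h$ with $m$ marked points and a non-zero tangent vector
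at each. Its topological fundamental group $\G_{h,\vec m}$ is the mapping class
group of a surface of genus $h$ with $m$ boundary components. Set
$$
\E_\nu=\prod_i\M_{g_i,\vec n_i}\qquad\text{and}\qquad
\G_\nu=\prod_i\G_{g_i,\vec n_i}.
$$
The tangent vectors trivialize the normal line of each node. Taking the trivial
$N$th root of each of these lines lifts $\E_\nu\to\Mbar_\nu$ to a morphism
$\E_\nu\to X_\nu$, which is smooth by (1). When $\nu\subset\nu'$, inclusion of
subsurfaces induces a homomorphism $\G_{\nu'}\to\G_\nu$, and the square
\begin{equation}
\label{eq:plumbing}
\vcenter{\xymatrix{
\Ghat_{\nu'}\ar[r]\ar[d] & \pi_1(X_{\nu',\Kbar})\ar[d] \cr
\Ghat_\nu\ar[r] & \pi_1(X_{\nu,\Kbar})
}}
\end{equation}
commutes up to conjugation. Indeed, over $\C$ the left map is induced by opening
the extra nodes with a positive plumbing parameter $\epsilon$. Letting
$\epsilon^{1/N}$ tend to $0$ gives a homotopy in the root stack.

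\section{Proof of Theorem~\ref{thm:main}}

\subsection{Reduction to dimension one}

A {\em handle} is a subsurface $P\subset S$ of genus $1$ with one boundary
component. It defines a homomorphism $\phi_P:\Ghat_{1,\vec1}\to\Ghat_{g,n}$. Set
$J_1=J(\M_{1,\vec1})$.

\begin{theorem}
\label{thm:dim1}
For all $g$ and $n$, $J_{g,n}$ is the closed normal subgroup of $\Ghat_{g,n}$
generated by the groups $\phi_{a,b}(J_0)$ and $\phi_P(J_1)$, where $(a,b)$
ranges over the lantern pairs and $P$ ranges over the handles.
\end{theorem}

Let $\rho:\Ghat_{g,n}\to G$ be a finite quotient. Call $\rho$ {\em tame} if
there is an $N$ prime to $p$ such that $\rho(t_c)^N=1$ for all $c$. In this case
$\rho$ defines a $G$-torsor $Y$ over $X_\Kbar$, where $X=\Mbar_{g,n}(N)$. If
$X_\nu$ has relative dimension $1$, then all components of $S-\nu$ but one are
pairs of pants. The remaining one is a handle or is filled by a lantern pair.
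Every handle and every lantern pair arises in this way.

\begin{lemma}
\label{lem:strata}
Suppose that $\rho$ is tame and that $X_\nu$ has relative dimension $1$. If
$\nu$ corresponds to a handle $P$ (resp.\ a lantern pair $(a,b)$), then the
pullback of $Y$ to $X_\nu$ has good reduction if and only if $\rho$ kills
$\phi_P(J_1)$ (resp.\ $\phi_{a,b}(J_0)$).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:purity} and (\ref{eq:plumbing}), the pullback has good
reduction if and only if $\rho$ kills the image of $J(\E_\nu)$. Every
$\Gm$-torsor over $\M_{0,3}$ or $\M_{0,4}$ is trivial. So $\E_\nu$ is isomorphic
to $\M_{1,\vec1}\times\Gm^s$ in the first case and to $\M_{0,4}\times\Gm^s$ in
the second. By (\ref{eq:product}), $J(\E_\nu)$ is $J_1\times\Z_p^s$ or
$J_0\times\Z_p^s$. The fundamental group of $\Gm^s$ is generated by boundary
twists, so $\rho$ kills $\Z_p^s$. This settles the first case.

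In the second case, choose the identification of the four-holed sphere with the
standard one so that $t_a$ and $t_b$ project to $x$ and $y$. The section
$\Pihat\to\Ghat_\nu$ given by the product decomposition differs from the section
$x\mapsto t_a$, $y\mapsto t_b$ by a homomorphism $\Pihat\to\hat\Z^s$. This
homomorphism maps $J_0$ into $\Z_p^s$, because abelian coverings of $\M_{0,4}$
of degree prime to $p$ have good reduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim1}]
The case $(g,n)=(0,3)$ is trivial. The case $(1,1)$ follows from
Lemma~\ref{lem:purity}, applied to $\M_{1,\vec1}\to\M_{1,1}$. In the other
cases, we have to show that a finite quotient $\rho$ kills $J_{g,n}$ if and only
if it kills all $\phi_{a,b}(J_0)$ and all $\phi_P(J_1)$.

If $\rho$ kills $J_{g,n}$, it is tame by Section~\ref{sec:root}. If $\rho$ kills
all $\phi_{a,b}(J_0)$, it is also tame. Indeed, as $(g,n)\neq(1,1)$, each
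essential non-peripheral curve $a$ borders two distinct pairs of pants in some
pants decomposition. So it belongs to a lantern pair $(a,b)$, and $J_0$ contains
the pro-$p$ part of the closed subgroup generated by $x$. For tame $\rho$, the
equivalence follows from Proposition~\ref{prop:skeleton} and
Lemma~\ref{lem:strata}.
\end{proof}

There are no handles in genus $0$, so this proves Theorem~\ref{thm:main} when
$g=0$.

\subsection{Handles}
\label{sec:handles}

Suppose now that $g\ge2$ and that $\rho:\Ghat_{g,n}\to G$ is a finite quotient
that kills every $\phi_{a,b}(J_0)$. We have just seen that $\rho$ is tame. Let
$P$ be a handle and set $Z=\rho(\phi_P(J_1))$. By Theorem~\ref{thm:dim1}, it
remains to show that $Z$ is trivial.

Since $g\ge2$, there is a chain $c_1,c_2,c_3,c_4$ of simple closed curves such
that $P$ is a regular neighborhood of $c_1\cup c_2$. Here consecutive curves
meet once and all others are disjoint. Write $t_i$ for $t_{c_i}$.

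\begin{lemma}
\label{lem:commute}
The group $Z$ commutes with $\rho(t_3t_1^{-1})$.
\end{lemma}

\begin{proof}
A regular neighborhood $P'$ of $c_1\cup c_2\cup c_3$ is a torus with two holes.
Its boundary curves are essential, as each meets $c_4$ once. Choose a multicurve
$\nu$ whose complement consists of $P'$ and pairs of pants. Then
$\Mbar_\nu=\Mbar_{1,2}$. Forgetting one of the two points gives a surjection
$$
f:X_\nu\to\Mbar_{1,1}
$$
with connected geometric fibers. We apply Proposition~\ref{prop:fiber} to $f$,
with $b$ the nodal cubic. The torsor is a connected component of the pullback of
$Y$ to $X_{\nu,\Kbar}$, defined over a sufficiently large $K$.

Let $D$ be the reduced inverse image in $X_\nu$ of the boundary of
$\Mbar_{1,1}$. It lies over $\Delta_0\subset\Mbar_{1,2}$, so its normalization
is the image of an \'etale morphism from $X_{\nu\cup\{c_1\}}$. The surface
$P'-c_1$ is a four-holed sphere. By Lemmas~\ref{lem:strata}, \ref{lem:purity}
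and \ref{lem:descent}, the restriction of our torsor to $D_K$ extends to a
torsor over $D_R$. It therefore extends over every nilpotent thickening of
$D_R$, and hence over the fiber of $f$ at $b$. So the image of $J(X_\nu)$ in $G$
centralizes the image $G_0$ of the fundamental group of the geometric generic
fiber of $f$.

By (\ref{eq:plumbing}), with $\nu'=\nu\cup\{\partial P\}$, the normal subgroup
$J(X_\nu)$ contains the image of $J_1$. So $Z$ centralizes $G_0$. On the other
hand, $c_1$ and $c_3$ become isotopic when a hole of $P'$ is filled in. So
$t_3t_1^{-1}$ lies in the kernel of $\G_\nu\to\G_{1,1}$, and therefore comes
from the fundamental group of a fiber of $\E_\nu\to\M_{1,1}$. This fibration
factors through $f$, so $\rho(t_3t_1^{-1})\in G_0$.
\end{proof}

\begin{lemma}
The group $Z$ is central in the image of $\rho\circ\phi_P$.
\end{lemma}

\begin{proof}
Set $v=t_3t_1^{-1}$. The group $Z$ commutes with $\rho(v)$ by
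Lemma~\ref{lem:commute}, and with $\rho(t_4)$ because $c_4$ is disjoint from
$P$. The braid relation gives
$$
vt_4v^{-1}=t_3t_4t_3^{-1}=t_4^{-1}t_3t_4.
$$
So the group generated by $v$ and $t_4$ contains $t_3$, and hence $t_1$. Thus
$Z$ commutes with $\rho(t_1)$. Now $J_1$ is normal in $\Ghat_{1,\vec1}$, and
$t_2$ is conjugate to $t_1$ in $\G_{1,\vec1}$. So $Z$ also commutes with
$\rho(t_2)$. Finally, $t_1$ and $t_2$ generate $\G_{1,\vec1}$.
\end{proof}

To finish the proof, choose $m\in\{3,4\}$ prime to $p$. Let $U$ be a connected
component of the moduli scheme over $W$ of elliptic curves with a full level $m$
structure. It is the complement in $\P^1_W$ of finitely many disjoint sections.
Every $\Gm$-torsor over $U$ is trivial, so there is a finite \'etale map
$$
U\times\Gm\cong U\times_{\M_{1,1}}\M_{1,\vec1}\to\M_{1,\vec1}.
$$
The fundamental group of $\Gm$ maps onto the central subgroup generated by
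$t_{\partial P}$, which is the kernel of $\G_{1,\vec1}\to\SL_2(\Z)$. A loop in
$U\times\{1\}$ about a cusp maps to a conjugate of $t_1^mt_{\partial P}^s$ for
some $s\in\Z$. Since $\rho$ is tame, all of these elements have order prime to
$p$ in $G$.

The image of $J(U)$ in $G$ lies in $Z$, so it is central in the image of
$\pi_1(U_\Kbar)$. It is trivial by Lemma~\ref{lem:central}. By
(\ref{eq:product}), the covering of $\M_{1,\vec1}$ defined by $\rho\circ\phi_P$
has good reduction after pullback to $U\times\Gm$. By Lemma~\ref{lem:purity}, it
has good reduction. So $Z$ is trivial, and Theorem~\ref{thm:main} is proved.
\qed

\begin{remark}
\label{rem:genus1}
Handles cannot be omitted in genus $1$. Take $m\ge 7$ prime to $p$. The compact
modular curve of level $m$ has genus $h>0$. Its $\Z/p$-torsors form a group of
rank $2h$ in characteristic $0$, and of rank at most $h$ in characteristic $p$.
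So one of them has bad reduction. Its Galois closure over $\M_{1,1}$ gives a
tame quotient of $\G_{1,1}$, and hence of $\G_{1,n}$, with bad reduction. The
twists about a lantern pair commute in $\SL_2(\Z)$. So every Belyi map of this
quotient is abelian of degree prime to $p$, and has good reduction.
\end{remark}

\section{Proof of Corollary~\ref{cor:galois}}

By Grothendieck's theorem \cite[Exp.~XIII]{SGA1}, $J_0$ maps trivially to every
quotient of $\Pihat$ of order prime to $p$. So Theorem~\ref{thm:main} implies
that $G$ is a quotient of
$$
\Ghat_{g,n}/J_{g,n}\cong\pi_1(\M_{g,n/W})\cong\pi_1^\tame(\M_{g,n/k}).
$$

The rest of the argument follows \cite[\S7]{HM}. The hypothesis on $G$ does not
involve the isomorphism $\Kbar\cong\C$. We may therefore choose this isomorphism
so that the given inertia group is the image of $I=\Gal(\Kbar/W[1/p])$. The
group $I$ acts on $\Ghat_{g,n}$ by conjugation via the section
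$I\to\pi_1(\M_{g,n/W[1/p]})$ defined by the tangential base point. By
Abhyankar's Lemma, each covering of $\M_{g,n/W}$ becomes trivial over
$$
W[[q_1^{1/N},\dots,q_{3g-3+n}^{1/N}]]\,[(q_1\cdots q_{3g-3+n})^{-1}]
$$
for some $N$. So $I$ acts trivially on its fiber over the tangential base point.
That is, the image of $I$ in $\pi_1(\M_{g,n/W})$ is trivial. It follows that $I$
acts trivially on $\Ghat_{g,n}/J_{g,n}$, and hence on $G$. \qed

\begin{example}
\label{ex:quantum}
Let $r\ge5$ be a prime and let $g\ge 2$. The $\mathrm{SO}(3)$ quantum
representation of level $r$ is a projective representation of $\G_g$ over
$\Z[\zeta_{4r},1/r]$ \cite{BHMV}. Reducing it modulo a maximal ideal with
residue field $\F$ gives a finite quotient of $\G_g$. Each pants decomposition
determines a basis of the representation, indexed by colorings of its curves
with $(r-1)/2$ colors.

Given a lantern pair $(a,b)$, choose a decomposition that contains $a$ and in
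which $b$ meets no other curve. Then $t_a$ and $t_b$ can change only the color
of $a$. So the group that they generate is a subquotient of a product of copies
of $\GL_{(r-1)/2}(\F)$. By Corollary~\ref{cor:galois}, the corresponding
covering of $\M_g$ has good reduction at every prime that does not divide the
order of $\GL_{(r-1)/2}(\F)$. This set of primes does not depend on $g$,
although the rank of the representation grows exponentially with $g$.
\end{example}

\end{document}
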